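# Which knotted surfaces can share a shadow?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every classical knot diagram can be unknotted by crossing changes. Ogasa showed that the analogous statement fails for n-knots with n ≥ 3, and left the case of 2-knots open. We show that it fails for 2-knots: every knotted surface in ℝ⁴ has a generic projection to ℝ³ that determines it up to mirror image. More generally, a set of knot types of a closed connected surface is the set of all lifts of one projection if and only if it is finite, nonempty and closed under mirror image.

## 1. Introduction

We work in the smooth category. Let Σ be a closed connected surface, orientable or not, and let π: ℝ⁴ = ℝ³×ℝ → ℝ³ be the projection. A *knot* is an isotopy class of embeddings Σ → ℝ⁴.

A map f: Σ → ℝ³ is *generic* if, over a neighbourhood of each point of its image, it is one of the following:

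- one, two or three transverse sheets (a *simple*, *double* or *triple point*);
- the cross-cap (u,v) ↦ (u,v²,uv) (a *branch point*).

Generic maps are open and dense. A *lift* of f is an embedding (f,h): Σ → ℝ³×ℝ, and its *mirror image* is (f,−h). A *shadow* is a generic map that has a lift.

Write L(f) for the set of knots represented by lifts of f. These are the knots obtained from a broken surface diagram with shadow f by crossing changes along double curves. A generic map is determined by its image up to reparametrization, so our results also hold when knots and projections are regarded as subsets.

**Problem.** Does every shadow have an unknotted lift?

For immersed spheres this is the case n = 2 of Ogasa's Problem 1.1 [Og]. For orientable surfaces it is Question 1.1 of Al Kharusi and Yashiro [AY]. The classical analogue underlies the computation of invariants by skein relations; see [Bu] for a recent discussion of this point for 2-knots.

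### Previous results

- Ogasa [Og] constructed, for each n ≥ 3, projections of n-knots all of whose lifts are knotted. His proof starts from the signature of 3-knots, and he states that the case n = 2 is open.
- Tanaka [Ta] proved that a shadow of an oriented surface with no triple or branch points has a lift with knot group ℤ.
- Al Kharusi and Yashiro [AY] proved that a form of unknottability persists under certain Roseman moves. They also unknotted a diagram of the 2-twist-spun trefoil.
- Giller [Gi] proved an unknotting theorem for a different operation, in which one passes through immersed surfaces in ℝ⁴ and changes the projection along the way. See also Iwakiri [Iw].

### New results

**Main Theorem.** A set of knots Σ → ℝ⁴ equals L(f) for some shadow f if and only if it is finite, nonempty and closed under mirror image.

**Corollary 1.** Every knot K has a shadow whose lifts represent only K and its mirror image. If Σ is orientable, this shadow can be chosen to be an immersion. In particular, the Problem has a negative answer, and every nontrivial 2-knot has a projection that is a counterexample.

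**Corollary 2.** Any two knots Σ → ℝ⁴ differ by crossing changes on a single diagram. In particular, every knot also has a diagram that can be unknotted by crossing changes.

The Main Theorem combines two independent results. An *order* s on f is a consistent choice of over/under information, and K(f,s) is the resulting knot. Both are defined in Section 2.

**Theorem A (selection).** Let f be a shadow and T a nonempty set of orders on f with T = −T. There is a shadow f′, with the same branch points as f, such that L(f′) = {K(f,s) : s ∈ T}.

**Theorem B (common shadows).** Any finitely many knots Σ → ℝ⁴ have a common shadow.

*Deduction of the Main Theorem and corollaries.* A shadow has finitely many orders, so necessity follows from Lemma 1 below. Conversely, given a set 𝒦 as in the statement, Theorem B gives f with 𝒦 ⊂ L(f). Apply Theorem A to T = {s : K(f,s) ∈ 𝒦}.

For Corollary 1, apply Theorem A with T = {s,−s} to any diagram (f,s) of K. If Σ is orientable, start from a diagram without branch points, which exists by [Gi, CS1]. Corollary 2 is a case of Theorem B. ∎

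Theorem A and Corollary 1 extend to all higher dimensions (Theorem C in Section 5).

### Method and credits

The starting point is the treatment of crossing changes by Carter, Kamada, Saito and Satoh [CKSS, §5]. They use the fact that a crossing change passes freely through a triple point whose third sheet is on top or at the bottom. They carry the effect of the change in a thin strand routed through the diagram, and so make crossing changes up to bordism.

We also route thin tubes through the diagram, and we keep triple points consistent by placing one sheet on top or at the bottom. Our tubes come from isotopies rather than surgeries, so they preserve the knot type. We use them to prescribe which crossing changes are possible.

Combinatorial criteria for the existence of a lift are in [Gi, CS2]. Ben Hadar [BH] and Gorelov [Go] encode Boolean formulas by triple points in order to study existence. Here we must also control the isotopy class of every lift. Boundary twisting and pushing intersections off a disc are standard techniques [FQ, Ch. 1].

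## 2. Orders

For a map f, put

Δ(f) = {(x,y) : x ≠ y, f(x) = f(y)}.

The *reverse* of (x,y) is (y,x). If f is generic, Δ(f) is a 1-manifold with finitely many components. These are the double curves, each with an ordering of its two sheets.

An *order* on f is a locally constant function s: Δ(f) → {±1} such that the relation "x is over y when s(x,y) = 1" is a strict total order on every fibre of f. A lift (f,h) induces the order sign(h(x) − h(y)).

**Lemma 1.**

(a) Every order s on a generic map f is induced by a lift, and this lift is unique up to isotopy. Denote its class by K(f,s). Then K(f,−s) is the mirror image of K(f,s).

(b) Let f_t, for t ∈ [0,1], be a homotopy between generic maps. Suppose it is stationary over a neighbourhood of the branch points of f₀, and each f_t is an immersion elsewhere. Let s be an order on the map F(x,t) = (f_t(x),t), with restrictions s_t. Then K(f₀,s₀) = K(f₁,s₁).

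*Proof.* In the setting of (b), each q ∈ ℝ³×[0,1] has a neighbourhood O_q and a smooth function h_q on F⁻¹(O_q) that induces s there:

- If q is not a branch point, its fibre is finite. Take O_q so small that its preimage consists of one embedded sheet for each point of the fibre, with s constant on the pairs joining any two given sheets. Let h_q be the rank of the sheet in the order.
- If q is a branch point, take h_q = ±v in cross-cap coordinates, with the sign dictated by s.

Choose a partition of unity ρ_q subordinate to this cover, and put h = ∑ (ρ_q∘F) h_q. The weights are constant on fibres, so h induces s. At a cross-cap the kernel of df_t is spanned by ∂_v, and ∂_v h = ±1. Hence (f_t,h_t) is an isotopy of embeddings.

The constant homotopy gives existence in (a). Suppose h and h′ induce the same order on f. Then ∂_v h and ∂_v h′ have the same sign at each cross-cap, so every convex combination of h and h′ defines a lift. This proves uniqueness, and (b) follows. ∎

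## 3. Fingers, variables and clauses

Fix a smooth even function λ: ℝ → [0,1] with λ(0) = 1, λ″(0) < 0, λ′ < 0 on (0,1), and λ = 0 on [1,∞).

Let f be generic. Let δ ⊂ ℝ³ be an embedded arc that starts on f(Σ), ends off f(Σ), and meets f(Σ) only transversally at simple points. A thin cylinder around δ has coordinates (a,z), with z = (z₁,z₂) and |z| ≤ 2, in which δ = [0,ℓ]×{0} and f(Σ) consists of the discs

a = 0, a = a₁, …, a = a_r, where 0 < a₁ < … < a_r < ℓ.

To *push a finger along δ* is to replace the first disc by the graph a = ℓλ(|z|). The resulting map f′ is generic. It has the old double curves, r new double circles, and no new triple points.

**Lemma 2.** The orders s′ on f′ are exactly the orders s on f, extended by an arbitrary choice along each new double circle. Moreover, K(f′,s′) = K(f,s).

*Proof.* The first statement holds because the new circles contain no triple points. For the second, use the homotopy a = tℓλ(|z|). Throughout it, compare the moving disc with each stationary disc as s′ does. Now apply Lemma 1(b). ∎

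We need some bookkeeping. A *marking* of f is a list of *marks* μ₁,…,μ_k ∈ Δ(f) lying over distinct double points. The *table* of the marked map is the set of rows

(K(f,s); s(μ₁), …, s(μ_k)),

as s ranges over the orders on f. A mark is *isolated* if its component of Δ(f) is a circle containing no other mark and no reverse of any mark.

All modifications below avoid the images of the existing marks and the branch points. By Lemma 2, pushing a finger preserves the table and keeps isolated marks isolated.

**Lemma 3.** Each of the following can be done while keeping isolated marks isolated.

(a) *Adding a variable.* Modify f and add one mark, so that the new table consists of the old rows, each extended by either sign.

(b) *Adding a clause.* Modify f and add three isolated marks, so that the new table consists of the old rows, each extended by any three signs that are not all equal.

*Proof.* (a) Push a finger with r = 1 and mark the new circle.

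(b) Create an unmarked double circle as in (a). Let X₁ and X₂ be the two sheets at a point p of it. Choose an arc that starts at a nearby simple point, passes through p, and otherwise misses the image. Take it transverse to all three sheets it meets.

In suitable cylinder coordinates the arc is [0,2]×{0}, and the sheets are

X₁: a = 1 + εz₁,  X₂: a = 1 − εz₁,  X₃: a = 0.

By rescaling z we can make ε > 0 as small as we like. Replace X₃ by the graph a = 2λ(|z|). For small ε, it meets each of X₁ and X₂ transversally in one circle. There are exactly two new triple points, at z₁ = 0 and λ(z₂) = 1/2.

Mark one pair of each of the types (X₁,X₂), (X₂,X₃) and (X₃,X₁). These marks are isolated. Their signs define a total order of the three sheets exactly when they are not all equal. Use this total order throughout the homotopy a = 2tλ(|z|). By Lemmas 1(b) and 2, the knot is unchanged. ∎

## 4. Tying two double curves together

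The next proposition is the main step in Theorem A.

**Proposition 4.** Let μ₁ be an isolated mark of f and μ₂ another mark. Then f can be modified so that the new table consists exactly of the old rows with s(μ₁) = s(μ₂). Isolated marks other than μ₁ and μ₂ remain isolated.

We will join the two double curves by pushing one sheet across a disc in ℝ³. Fingers are used first to make such a disc exist, and then to ensure that the push imposes no other condition and creates no other knot.

### Step 1. Finding a disc

For i = 1,2, choose a pair (x_i,y_i) close to μ_i on the same component of Δ(f), lying over an unmarked double point p_i.

Since Σ is connected, there are disjoint embedded arcs α from x₁ to x₂ and β from y₁ to y₂. By general position we may assume that:

- the arcs are transverse to the preimages of the double curves, including at their ends;
- their images avoid triple points, branch points and marked points;
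- J = f(α) ∪ f(β) is a simple closed curve, with corners at p₁ and p₂.

The map f embeds each of two thin strips U_α and U_β around the arcs. We arrange three further properties.

**(i) The arc f(β) leaves f(U_α) on the same side at both ends, and likewise with α and β exchanged.**

If the first condition fails, reroute β near y₂ so that it arrives from the other side of the double curve. If the second fails, do the same with α near x₂. These two adjustments are independent.

Given (i), choose a vector field along f(α) that is transverse to f(U_α) and points along f(β) at both ends. Choose a similar field along f(β). Together they define a collar of J that fills the angle at each corner. This collar gives J a framing.

**(ii) J is unknotted.**

If J is knotted, choose a classical crossing change that lowers its unknotting number. Such a change pushes one strand of J across another along an arc δ, with a specified twisting. Slide both ends of δ along J to simple points of f(α). Put δ in general position with respect to f, and prolong it slightly past its second end.

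Choose cylinder coordinates, with the specified twisting, in which the two strands are {a = 0, z₂ = 0} and {a = a_r, z₁ = 0}. Pushing a finger along δ performs the crossing change on J. It preserves the table, the general position conditions and (i). Repeat until J is unknotted.

**(iii) The framing is zero.**

Choose coordinates (a,b,c) at p₁ in which f(U_α) = {a = 0}, f(U_β) = {c = 0}, f(α) is the positive c-axis, and f(β) is the positive a-axis. Let R rotate the sphere of radius r about the a-axis through an angle θ(r). Here θ passes monotonically from 2πj near r = 0 to 0 outside a small ball, with j ∈ ℤ.

The diffeomorphism R preserves f(U_α) and fixes f(β) pointwise. Replace α by the arc in U_α whose image is R(f(α)). The new curve is R(J), so it is still unknotted. Its collar agrees with the image of the old collar along the new α, and differs from it by j full turns along β. A suitable j makes the framing zero. For generic θ, the earlier conditions persist.

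By (ii) and (iii), the collar extends to an embedded disc bounded by J. Enlarge it slightly to an open disc Π. Along J, the disc Π is transverse to all sheets and double curves. Perturb it away from J so that this holds everywhere, and so that Π misses triple points, branch points and marked points.

Now f⁻¹(Π) is a 1-manifold. The map f immerses it in Π with transverse double points, which we call *crossings*. Shrink Π around the disc bounded by J, and identify it with the (u,v)-plane so that:

- the u-axis is the image of the component A of f⁻¹(Π) containing α;
- f(β) lies in W = {|u| ≤ 1, 0 ≤ v ≤ λ(u)} and misses the upper edge ω = {|u| ≤ 1, v = λ(u)};
- the curves other than A meet ω transversally, away from crossings and from the ends of ω.

Put C = f⁻¹(W) ∖ A. This is a compact 1-manifold. Call an end of C *attached* if it maps to the u-axis, and *free* if it maps to ω. The arc β is a component of C with two attached ends.

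### Step 2. Cutting the other curves

Choose *cut points* on C ∖ β, away from crossings: one on each closed component, and one near each attached end. In the second case, call the arc between the attached end and its cut point a *stub*. Take the stubs so short that they contain no crossing in the interior of W.

Draw disjoint arcs in Π from the images of the cut points, through the interior of W, to points just beyond ω. Choose them transverse to all curves and to ω. They must avoid the crossings and, except at their starting points, the stubs. This is possible because the stubs are disjoint slits attached to the lower edge of W.

Push a finger along each of these arcs, using cylinder coordinates in which Π = {z₂ = 0}. Call the resulting map f₀, and put C₀ = f₀⁻¹(W) ∖ A.

Each finger meets Π in a hairpin whose tip lies outside W. Thus C₀ is obtained by cutting C at the cut points and prolonging each loose end to ω. Call the added arcs *finger sides*, and call the rest of C₀ *old*. We have:

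**(P1)** Every component of C₀ other than β is either a stub followed by one finger side, or an arc with two free ends.

**(P2)** Every crossing of C₀ with itself is between two old arcs, or between an old arc and a finger side. No such crossing involves a stub.

### Step 3. Pushing a sheet across W

Choose a vector field transverse to Π and tangent to all sheets. Its flow gives coordinates (u,v,z), with |z| ≤ 2, near W. In these coordinates f₀ is the product of its restriction over Π with the identity in z.

The sheet through A has coordinates (u,z). Let Q be the square |u|,|z| ≤ 1 in this sheet. Define

f_t(u,z) = (u, tλ(u)λ(z), z) on Q,  and f_t = f₀ elsewhere.

The map f₁ is generic. Transversality holds for 0 < |z| < 1 because λ′(z) ≠ 0. It holds at z = 0 because ω is transverse to C₀ and contains no crossing. It holds at |z| = 1 because f₀ is generic.

For q ∈ C₀, write f₀(q) = (u(q),v(q)). The pairs of f_t with first entry in Q are the pairs ((u(q),z),(q,z)) such that

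v(q) = tλ(u(q))λ(z),  q ∈ C₀,  |z| ≤ 1.  (1)

For a component E of C₀, let Z_t(E) be the set of these pairs with q ∈ E. Call a pair *stationary* if neither entry lies in the interior of Q. Every pair of f_t is stationary, lies in some Z_t(E), or is the reverse of a pair in some Z_t(E).

At t = 0, equation (1) gives one segment for each attached end. To see what it gives at t = 1, note that v(q)/λ(u(q)) lies in [0,1]. This ratio is 0 exactly at attached ends and 1 exactly at free ends. So Z₁(E) consists of two copies of E, one with z ≥ 0 and one with z ≤ 0, glued at the free ends.

By (P1), Δ(f₁) arises from Δ(f₀) by the following changes and their reverses:

- A component containing a stub replaces one segment by an arc with the same ends.
- A component with two free ends adds a circle.
- The component β replaces the segments through (x₁,y₁) and (x₂,y₂) by two parallel copies of β.

In particular, isolated marks other than μ₁ and μ₂ remain isolated. We also obtain:

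**(P3)** For each E, the set Z₁(E) lies in a single component of Δ(f₁).

Indeed, if E ≠ β, then Z₁(E) is connected. For E = β, recall that μ₁ is isolated. So the component of Δ(f₀) through (x₁,y₁) is a circle containing none of (x₂,y₂), (y₁,x₁), (y₂,x₂). What remains of this circle after the changes is an arc joining the two copies of β.

### Step 4. Every new row is an old row with s(μ₁) = s(μ₂)

Let s₁ be an order on f₁. By (P3), it has a constant value σ(E) on each Z₁(E). Define s_t to be s₁ on stationary pairs, σ(E) on Z_t(E), and −σ(E) on the reverses.

These rules agree where they overlap, which is at attached ends with z = ±1. They are given on finitely many closed sets, so the resulting function is locally constant on the space of all pairs of the homotopy.

Transitivity needs checking only on three-point fibres that meet the interior of Q. Such a fibre lies over a crossing between points q ∈ E and q′ ∈ E′. Its three signs are

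σ(E),  σ(E′),  s₁((q,z),(q′,z)).

The last sign does not depend on z. The same three signs therefore occur at a triple point of f₁ over this crossing, so they are transitive.

Lemma 1(b) gives K(f₁,s₁) = K(f₀,s₀). The values at the marks are unchanged, and

s₀(μ₁) = s₀(x₁,y₁) = σ(β) = s₀(x₂,y₂) = s₀(μ₂).

Since f₀ was obtained by pushing fingers, its table is the old table.

### Step 5. Every old row with s(μ₁) = s(μ₂) survives

Let s be an order with s(μ₁) = s(μ₂) on the map obtained in Step 1. By mirror symmetry we may assume that both values are +1.

Extend s to an order s₀ on f₀ by placing each finger of Step 2 over every sheet that it pierces. If E contains a stub, let σ(E) be the value of s₀ on the segment Z₀(E). For all other E, including β, put σ(E) = +1. Define s_t as in Step 4, now using s₀ on the stationary pairs. The rules again agree on their overlaps.

By (P2), there are two kinds of three-point fibre to check:

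- At a crossing of two old arcs, the moving sheet is over both other sheets.
- At a crossing of an old arc with a finger side, the old sheet is under both other sheets.

A relation on three sheets with a top sheet or a bottom sheet is transitive. So s₁ is an order on f₁. By Lemmas 1(b) and 2, it gives the same row as s. This proves Proposition 4. ∎

## 5. Proof of Theorem A

We may assume that T omits some order. Choose marks μ₁,…,μ_k, one on each double curve of f, so that an order is determined by its values on them. Since T is nonempty and T = −T, we have k ≥ 2.

For signs e₁,…,e_j, write NAE(e₁,…,e_j) for the statement that they are not all equal. An order s lies in T if and only if

NAE(τ(μ₁)s(μ₁), …, τ(μ_k)s(μ_k)) holds for every order τ ∉ T.

These conditions can be rewritten as three-term conditions with auxiliary variables. Indeed, NAE(e₁,e₂) is equivalent to NAE(e₁,e₁,e₂). For j ≥ 4, NAE(e₁,…,e_j) holds if and only if there is a sign w with

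NAE(e₁,e₂,w) and NAE(−w,e₃,…,e_j).

Use Lemma 3(a) to add a mark for each auxiliary variable. Each entry of each three-term condition is then the value of the order on a mark or on the reverse of a mark.

For each such condition, add three isolated marks by Lemma 3(b). Tie them, one at a time, to the three entries of the condition by Proposition 4. The proposition also applies to the reverse of a mark, since reversing a mark only negates a column of the table.

The final table consists of the rows that satisfy all the conditions. The knots occurring in it are exactly the K(f,s) with s ∈ T. No step has changed the branch points. ∎

**Theorem C.** For n ≥ 3, Theorem A holds for self-transverse immersions of a closed connected n-manifold in ℝⁿ⁺¹ and their lifts to ℝⁿ⁺². Consequently, every n-knot has an immersed projection whose lifts represent only that knot and its mirror image.

*Proof.* Lemmas 1–3 hold with z ∈ ℝⁿ and with (n−1)-spheres in place of circles. Isolation of marks is no longer needed. Proposition 4 changes in three places.

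- In Step 1, arrange (i) as before. The circle J is unknotted in ℝⁿ⁺¹. Any two nowhere-zero normal fields along it are homotopic, since Sⁿ⁻¹ is simply connected. So the collar extends to a disc without (ii) or (iii). A generic Π meets the double locus in points and misses the triple locus, which has codimension 3.
- In Step 2, take Π = {z₂ = … = z_n = 0} in the cylinder coordinates.
- In Step 3, take z ∈ ℝⁿ⁻¹ and use λ(|z|). Then Z₁(E) is E×Sⁿ⁻² with the sphere over each free end collapsed to a point. This is connected, so (P3) holds at once.

Steps 4 and 5 and the deduction of Theorem A are unchanged.

For the last assertion, use the compression theorem [RS]: a closed n-manifold in ℝⁿ⁺¹×ℝ with a nowhere-zero normal field is isotopic to one whose projection to ℝⁿ⁺¹ is an immersion. An n-knot has trivial normal bundle, so this applies. Make the projection self-transverse and take T = {s,−s}. ∎

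Unlike Ogasa's examples, these projections generally have triple points. For oriented surfaces with non-cyclic knot group, triple points are unavoidable in an immersed shadow as in Corollary 1, by Tanaka's theorem [Ta].

## 6. Proof of Theorem B

We change one lift by a homotopy, and make all the other lifts follow its projection by isotopies.

### 6.1. Ordered homotopies

A *generic immersion* Σ → ℝ⁴ is an immersion whose only multiple points are transverse double points, called *nodes*. It is *ordered* if, at each node, one preimage is called upper and the other lower. An *isotopy* of generic immersions is a homotopy through generic immersions.

We use two classical facts.

- Any two embeddings of a closed connected surface in ℝ⁵ are isotopic [Wu].
- After a small perturbation relative to its ends, a homotopy between generic immersions in ℝ⁴ is a finite sequence of isotopies, finger moves, Whitney moves, and births and deaths of local kinks [FQ, §1.6].

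**Lemma 5.** Any two embeddings Σ → ℝ⁴ are related, through ordered generic immersions, by isotopies and the following moves. Nodes not involved in a move keep their ordering.

- **(K)** Add a local kink of either sign, with either ordering.
- **(F)** Perform a finger move in which the finger is upper at both new nodes, or lower at both.
- **(W)** Perform a Whitney move in which one boundary arc of the Whitney disc joins the two upper preimages.

*Proof.* Take an isotopy between the two embeddings in ℝ⁴×ℝ. Perturb it so that its projection to ℝ⁴ is a homotopy as in the second fact. Order each node by the fifth coordinate.

The two nodes of a finger or Whitney move appear or disappear at a single tangency. There the two sheets have different fifth coordinates, so the same sheet is upper at both nodes.

It remains to replace the death of a kink. Add a kink of the opposite sign beside it, and cancel the two by the standard Whitney move. Order the new node so that this move has type (W). ∎

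### 6.2. Systems and shears

A *system* is a tuple of maps g_j = (f,h_j), for 0 ≤ j ≤ m, with a common projection f, such that:

- g₀ is an ordered generic immersion;
- g₁,…,g_m are embeddings;
- h_j(x) > h_j(y) for all j ≥ 1, whenever x and y are the upper and lower preimages of a node of g₀.

Small perturbations of f and the h_j preserve these conditions and all the isotopy classes. We may therefore make f generic whenever needed.

A *shear* is a diffeomorphism S(p,w) = (p, w + φ(p)) of ℝ³×ℝ. Fix an index i and a closed disc D ⊂ Σ that f embeds. Extending h_j − h_i from f(D) to ℝ³ gives shears S_j with

S_i = id,  and g_j = S_j g_i on D.  (2)

**The transfer construction.** Let X ⊂ ℝ⁴ be compact and disjoint from g_i(∂D). Let ψ be the end of an ambient isotopy supported in a sufficiently small neighbourhood of X. Put

g_j′ = S_j ψ g_i on D,  and g_j′ = g_j elsewhere.

These maps have a common projection. If S_j(X) misses g_j(Σ ∖ int D), then

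g_j′ = (S_j ψ S_j⁻¹) g_j.

In that case g_j has changed by an ambient isotopy supported near S_j(X).

**Lemma 6.** Let γ ⊂ ℝ⁴ be an arc starting at g_i(x). Suppose that π embeds γ, that p = f(x) is a simple point of f, and that π(γ) is transverse to f at p. For each j ≠ i, let Y_j be a compact set that misses g_j(x) and meets the line π⁻¹(p) in at most one point.

Then, for a small disc D around x, the shears in (2) can be chosen so that, for every j ≠ i, the arc S_j(γ) misses Y_j and meets g_j(Σ) only at its starting point.

*Proof.* Take D so small that f(D) ∩ π(γ) = {p}. By transversality, there is a smooth function ρ on ℝ³ that vanishes on f(D) and is positive on π(γ) ∖ {p}. Adding a multiple of ρ to the function defining S_j preserves (2).

Suppose Y_j ∩ π⁻¹(p) is empty or lies below g_j(x). Choose a short initial segment of π(γ) that meets f(Σ) only at p, and over which Y_j lies strictly below S_j(γ). Add Mρ with M > 0 large. Over the initial segment, this only raises the arc. Over the rest of π(γ), it raises the arc above all of g_j(Σ) ∪ Y_j.

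If the point of Y_j lies above g_j(x), subtract Mρ instead. ∎

When Y_j is empty, either sign may be used.

### 6.3. Realizing the moves

**Proposition 7.** Let (g₀,…,g_m) be a system, and let g₀* be obtained from g₀ by (K), (F) or (W). There is a system (g₀′,…,g_m′) such that g₀′ is isotopic to g₀* as an ordered immersion, and g_j′ is isotopic to g_j for all j ≥ 1.

*Proof.* We may assume that f is generic and that the nodes lie over double points of f.

**Move (K).** On the unit sphere, consider the maps

k₀(x,y,z) = (x,y,xz,εyz),  k_j(x,y,z) = (x,y,xz,ε′z) for j ≥ 1,

where ε, ε′ ∈ {±1}. They have a common projection. The map k₀ is Whitney's sphere with one kink, whose sign is controlled by ε. For j ≥ 1, the map k_j is an unknotted embedding, as one sees by scaling its third coordinate to zero. The sign ε′ gives either ordering of the node.

Place a small copy of the common projection beside a simple point of f. Join it to the sheet by a short straight tube, and lift the tube by interpolating heights. This forms the connected sums g_j # k_j with a common projection. It adds the required kink to g₀ and preserves the other isotopy classes.

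**Move (F).** The move is guided by an arc γ that starts on g₀(Σ) and ends just past a second point g₀(y). It applies an ambient isotopy, supported arbitrarily near γ, to a small disc D around the starting point only.

By general position, γ satisfies the hypotheses of Lemma 6 with i = 0 and all Y_j empty. Apply the transfer construction with X = γ. This performs the move on g₀ and changes each other g_j by an isotopy.

The two new nodes lie near g₀(y). Raising the arcs in Lemma 6 puts the finger above the sheet through y in every g_j with j ≥ 1. Lowering them puts it below. So either required ordering is realized.

**Move (W).** Let V be the Whitney disc, with boundary g₀(α) ∪ g₀(β). Here α joins the upper preimages x₁, x₂, and β joins the lower preimages y₁, y₂. The move applies an ambient isotopy, supported arbitrarily near V, to a thin disc neighbourhood D of α only. We will arrange that the transfer construction applies with X = V.

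*Choice of shears.* Perturb the arcs, and V with them, so that they avoid the cross-caps and are transverse to the preimages of the double curves. We may also assume that f is injective on α ∪ β, except that f(x₁) = f(y₁) and f(x₂) = f(y₂).

For thin D, the map f embeds D, and f(D) meets f(β) only transversally at its ends. Also D misses β and the preimages of all other nodes. Choose shears satisfying (2) with i = 0.

Let j ≥ 1. The point S_j g₀(y₁) = g_j(x₁) lies above g_j(y₁), by the definition of a system. The same holds at y₂. Add to the function defining S_j a large multiple of a function that vanishes on f(D) and is positive on the interior of f(β). This achieves:

S_j g₀(y) lies strictly above g_j(y) for every y ∈ β.  (3)

Put V_j = S_j(V), so that V₀ = V. For j ≥ 1, put

B_j = {x ∈ Σ ∖ α : g_j(x) ∈ V_j}.

By (2), B_j misses D. Our aim is to make every B_j empty.

*General position.* Perturb V relative to its boundary so that π|V is in general position, both by itself and with respect to f. Then the set

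Γ = {(x,w) ∈ (Σ ∖ int D)×V : f(x) = π(w)}

is one-dimensional. Apart from the arc {(y,g₀(y)) : y ∈ β} and an at most countable set, every point of Γ satisfies:

**(G)** w is interior to V, the point f(x) is simple for both f and π|V, and the two maps are transverse there.

Points of B_j correspond to zeros on Γ of the height difference between g_j(x) and S_j(w). By (3), there are no zeros on the exceptional arc. Perturb h₁,…,h_m away from D so that all zeros are nondegenerate, satisfy (G), and occur for only one j at a time. The sets B_j are then finite and pairwise disjoint, and they represent transverse intersections.

*Removing an intersection.* Let x ∈ B_i, with i ≥ 1. Choose an arc γ in V_i from g_i(x) to an interior point of the edge S_i g₀(β), and prolong it slightly beyond that edge. The disc V_i meets g_i(Σ) only in g_i(α) and finitely many interior points. So we can choose γ to meet g_i(Σ) only at its start.

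For a generic such arc, π embeds γ, and π(γ) is transverse to f at its start. Also π(γ) misses the images under f of all other points of B₁ ∪ … ∪ B_m.

Push the sheet of g_i at x along γ and off the edge of V_i, keeping V_i fixed. This changes g_i by an ambient isotopy supported near γ. It removes x from B_i and adds no point to B_i.

Now apply Lemma 6 to γ with Y_j = V_j for all j ≠ i, including j = 0. Its hypothesis holds: by (G), V_j has exactly one point over f(x), and this point is not g_j(x). The lemma gives a small disc around x and a separate family of shears. Use them to transfer the push to the other maps.

Each g_j with j ≠ i then changes only near x, by an ambient isotopy supported away from V_j. So we still have a system with the same isotopy classes, V is still a Whitney disc for g₀, and (2) still holds on D. The remaining points of the B_j still satisfy (G), because the image of f has changed only near π(γ). The total number of these points has dropped by one.

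*Conclusion.* After finitely many repetitions, V_j misses g_j(Σ ∖ int D) for every j ≥ 1. Apply the transfer construction with i = 0, X = V and the Whitney isotopy. It performs the Whitney move on g₀ and changes each other g_j by an ambient isotopy. The surviving nodes are untouched, so the result is a system. ∎

### 6.4. End of the proof

Use induction on the number of knots. A single knot has a shadow, by general position.

Suppose g₁,…,g_m have a common projection, and let K be another knot. Setting g₀ = g₁ gives a system with no nodes. By Lemma 5, a sequence of isotopies and moves takes g₀ to a representative of K.

The data of a move can be carried along any isotopy, so Proposition 7 applies to the moves in turn. We obtain a system of embeddings representing K and the original m knots. A final small perturbation makes their common projection generic. This proves Theorem B, and with it the Main Theorem. ∎
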